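\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
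\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[DT theory and resolutions of Calabi-Yau $4$-orbifolds]{Donaldson-Thomas Theory and Resolutions of Calabi-Yau $4$-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a crepant resolution formula for the Donaldson-Thomas invariants of curves on projective Calabi-Yau $4$-orbifolds with Kleinian and polyhedral isotropy. The formula contains a term, absent in dimension three, that counts surfaces in the resolution. We show that this term cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}

A Calabi-Yau orbifold $\cZ$ and a crepant resolution $W$ of its coarse space are expected to carry the same enumerative information. For hard-Lefschetz $3$-orbifolds, Bryan--Cadman--Young \cite{bcy} made this precise in Donaldson-Thomas (DT) theory by conjecturing that
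\begin{equation}\label{eqn:bcy}
\frac{DT_\beta(\cZ)}{DT_0(\cZ)}=\frac{DT_\beta(W)}{DT_{exc}(W)}
\end{equation}
for every multi-regular curve class $\beta$. Ross \cite{ross} treated toric orbifolds with transverse $A$-singularities. Beentjes--Calabrese--Rennemo \cite{bcr} treated all projective ones, and found that \eqref{eqn:bcy} has to be read as an equality of rational functions.

DT invariants also exist in dimension four \cite{bj,ot}. There, Cao--Kool--Monavari \cite{ckm} have conjectured a crepant resolution correspondence for $\beta=0$. To our knowledge, no formula has been proposed for $\beta\neq0$. In this paper we find such a formula and prove it. It differs from \eqref{eqn:bcy}.

\begin{maintheorem}[Theorem \ref{thm:main} and Proposition \ref{prop:example}]
Let $\cZ$ be a projective Calabi-Yau $4$-orbifold, strict and orientable, whose isotropy groups lie in $SU(2)$ or $SO(3)$. Let $W$ be its McKay resolution, and define DT invariants using the tautological insertion of any line bundle on the coarse space. Then for every multi-regular curve class $\beta$,
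\[
\frac{DT_\beta(\cZ)}{DT_0(\cZ)}=\frac{DT_\beta(W)+DS_\beta(W)}{DT_{exc}(W)}
\]
as rational functions. The series $DS_\beta(W)$ is an explicit sum of virtual integrals over pairs of homologous surfaces in the exceptional locus. It is nonzero in general, so \eqref{eqn:bcy} is false in dimension four.
\end{maintheorem}

The hypotheses and the series are spelled out in Section \ref{sec:dt}. No torus action is assumed, and the isotropy may be non-abelian. We deduce the Main Theorem from a correspondence for stable pairs, Theorem \ref{thm:pairs}, which holds for all curve classes and all descendent insertions.

Two ideas drive the proof. The first explains the surface term. The tautological insertion of a line bundle $L$ is the product, in Joyce's vertex algebra, of the moduli space of ideal sheaves with the single object $L^{-1}[1]$. When the stability condition moves from $\cZ$ to $W$, both factors have to be carried across the walls. The second factor then grows into a moduli space of surfaces in $W$, dual to the Hilbert scheme.

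The second idea produces the analytic continuation. We compute the stable pair series of $\cZ$ by wall-crossing with respect to a sequence of generating bundles $\cV_t$. Each $t$ gives a different formula for one rational function. We re-expand these formulas and let $t\to\infty$. All terms but one tend to zero, and the survivor is the series of $W$.

\subsection{Relation to other work}

Tautological invariants of $4$-folds were introduced by Cao--Kool \cite{ck} and by Nekrasov \cite{nek}, who interprets the insertion as an anti-brane. Their orbifold versions for $\beta=0$ were studied in \cite{ckm,st}, and Liu \cite{liu} proved the conjectured formula for $[\bC^4/\bZ_r]$. Those works are equivariant, and \cite{ckm} is $K$-theoretic. We do not treat these refinements here. The virtual theory of surfaces in $4$-folds is due to Bae--Kool--Park \cite{bkp}.

From dimension three we borrow the description of the McKay equivalence as a tilt \cite{cal}, the pairs of Bryan--Steinberg \cite{bs}, and the principle that changing stability re-expands a rational function \cite{bcr}. Proving rationality by combining wall-crossing with twisting by a line bundle goes back to Toda \cite{toda}, and it has been carried out with descendents on $3$-folds in \cite{aj,km}. Our intermediate pairs are orbifold versions of those of Cao--Toda \cite{ct}.

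Wall-crossing in dimension four was conjectured by Gross--Joyce--Tanaka \cite{gjt} and recently proved by Bojko--Kuhn--Liu--Thimm \cite{bklt}. We need it only for walls of a simple type, and we include a direct proof for these walls in Sections \ref{sec:virtual} and \ref{sec:wall}. No novelty is claimed for the methods of those two sections. They come from \cite{klt,bklt} and from \cite{moch,ny,joyce}, respectively.

\subsection{Plan of the paper}

Section \ref{sec:dt} defines the invariants, states the formula, and reviews the vertex operators. Section \ref{sec:pairs} contains the correspondence for stable pairs, which is the core of the paper. In Section \ref{sec:points} we account for zero-dimensional sheaves and deduce the Main Theorem. Section \ref{sec:surface} examines the surface term.

\section{Donaldson-Thomas theory}\label{sec:dt}

\subsection{General theory}

Let $\cZ$ be a smooth connected Deligne-Mumford stack of dimension four over $\bC$, with generically trivial isotropy and projective coarse space $Z$. We assume that $\cZ$ is \emph{strict Calabi-Yau}: $\omega_\cZ\cong\cO_\cZ$ and $H^i(\cO_\cZ)=0$ for $0<i<4$. We also assume that each isotropy group acts on the tangent space through the standard $SU(2)\subset SU(4)$ or $SO(3)\subset SU(4)$. All elements then have age at most one, as in \cite{ckm}.

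\subsubsection{The resolution}

Let $\pi:W\to Z$ be the Hilbert scheme of clusters in $\cZ$. \'Etale locally, it is the product of a line with the $G$-Hilbert scheme of $\bC^3$. So $\pi$ is a crepant resolution with fibers of dimension at most one \cite{bkr,bg}. By \cite{bkr,cht}, the universal cluster is the kernel of a $Z$-linear equivalence $\Phi:D^b(W)\to D^b(\cZ)$ with $\Phi(\cO)=\cO$. We use $\Phi$ to identify the two categories. This identification is the change of variables in our formula.

Locally on $Z$ we have $\Phi(C)=R\pi_*(\mathcal R\otimes C)$, where the tautological bundle $\mathcal R$ is globally generated and has $\cO$ as a summand. For a sheaf $C$, the complex $\Phi(C)$ therefore lies in degrees $0$ and $1$, and it is a sheaf exactly when $R^1\pi_*C=0$. Thus $\Coh(\cZ)$ is a tilt of $\Coh(W)$.

Let $\cA\subset\Coh(\cZ)$ be the category of sheaves of dimension at most one. Call a sheaf on $W$ \emph{vertical} if the image of its support in $Z$ has dimension at most one, and \emph{contracted} if this image is finite. Then $\cA$ has the torsion pair $(\cT,\cF)$, where
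\begin{align*}
\cT&=\{G[1]: G\text{ is vertical, and }\Hom(C,G)=0\text{ whenever }R^1\pi_*C=0\},\\
\cF&=\{C: C\text{ is vertical, and }R^1\pi_*C=0\}.
\end{align*}

\subsubsection{Classes}

Let $\fM$ be the stack of perfect complexes on $W$. Its connected components $\fM_a$ are indexed by a quotient $K$ of $K_0(W)$. Let $N\subset K$ be generated by $\cA$, and let $N_0\subset N$ be generated by the zero-dimensional sheaves on $\cZ$. A \emph{curve class} is a coset $\beta\in N/N_0$.

We always take Chern characters on $W$. Those of classes in $N$ begin with $\ch_2$, and those of classes in $N_0$ begin with $\ch_3$. Hence the Euler form satisfies
\begin{equation}\label{eqn:orthogonal}
\chi(N_0,N)=0.
\end{equation}
We call $\beta$ \emph{multi-regular} if $\ch_2(\beta)=0$ in $H^4(W,\bQ)$. This includes the class of every curve in $W$.

Fix a very ample line bundle $H$ on $Z$, and an ample line bundle $A$ on $W$. For $\alpha\in N$ put
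\[
s(\alpha)=\alpha\otimes H-\alpha\in N_0,\qquad \theta(\alpha)=\chi(\alpha)-\chi(\alpha\otimes A).
\]
We have $s(N_0)=0$, so $\alpha\otimes H^k=\alpha+ks(\alpha)$. For $E\in\cA$, the class $s(E)$ is that of a hyperplane section of $E$.

Choose vector bundles $\cV_\pm$ on $\cZ$ with $\theta=\chi(\cV_+,-)-\chi(\cV_-,-)$, and a generating bundle $\cV$ in the sense of \cite{nironi}. For an integer $t\geq0$ define
\[
\cV_t=\cV\oplus(\cV_+\otimes H^{-t})\oplus(\cV_-\otimes H^{t}),\qquad \ell_t=\chi(\cV_t,-),\qquad \ell=\ell_0 .
\]
The \emph{degree} of $\alpha$ is $d(\alpha)=\ell(s(\alpha))$. Each $\cV_t$ is generating, and
\begin{equation}\label{eqn:lt}
\ell_t=\ell+t\,\theta\circ s,\qquad \ell_t(\alpha\otimes H^k)=\ell_t(\alpha)+kd(\alpha).
\end{equation}

From now on we fix an integer $d_0\geq1$ and consider only classes of degree at most $d_0$. We also fix an irrational number $0<\gamma<1/d_0$ and put
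\[
\theta_\gamma=\theta-\gamma\ell .
\]

\subsubsection{Orientations}

The stack $\fM$ is $(-2)$-shifted symplectic \cite{ptvv}. We assume that it is \emph{orientable}, as is needed to define invariants. By Joyce--Upmeier \cite{ju}, this holds unless some $x\in H^3(W,\bZ)$ has $\int\bar x\cup Sq^2\bar x\neq0$ modulo $2$.

Call $a\in K$ \emph{even} if $\chi(a,a)$ is even. The even classes form a subgroup. We orient their components, and we set all virtual classes on the other components equal to zero. At a direct sum $E=E_1\oplus E_2$, the complex $\RHom(E,E)$ is the sum of the two diagonal terms and the hyperbolic complex on $\RHom(E_2,E_1)$. Comparing orientations, with the conventions of \cite[\S2.1]{bklt}, gives a sign $\epsilon(a_1,a_2)$. It is a $2$-cocycle with
\[
\epsilon(a_1,a_2)=(-1)^{\chi(a_1,a_2)}\epsilon(a_2,a_1).
\]
We record classes by symbols $\bq^a$ that multiply by the rule $\bq^a\bq^b=\epsilon(a,b)\bq^{a+b}$.

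Fix a line bundle $L$ on $Z$, and put $e=[\cO]$ and $e'=[L^{-1}[1]]$. We orient these two components so that the rigid objects $\cO$ and $L^{-1}[1]$ count as $+1$. For even $\alpha,\alpha'\in N$, write
\[
q^{\alpha,\alpha'}=\bq^{e-\alpha}\bq^{e'-\alpha'}(\bq^e\bq^{e'})^{-1},\qquad q^\alpha=q^{\alpha,0}.
\]
Up to sign, $q^{\alpha,\alpha'}$ is $q^{\alpha+\alpha'}$. By \eqref{eqn:orthogonal}, the monomials $q^\rho$ with $\rho\in N_0$ commute with all $q^\alpha$.

\subsection{The crepant resolution formula}

The Hilbert schemes $\Hilb_\alpha(\cZ)$ and $\Hilb_\alpha(W)$, for $\alpha\in N$, are moduli spaces of ideal sheaves. They carry Oh--Thomas virtual classes \cite{ot,bkp}. Let $L^{[\alpha]}$ be the tautological complex, with fiber $R\Gamma(\cO_Y\otimes L)$ at a substack or subscheme $Y$. With $c$ denoting the total Chern class, define
\[
DT_\beta(\cZ)=\sum_{\alpha\in\beta}q^\alpha\int_{[\Hilb_\alpha(\cZ)]^\vir}c(L^{[\alpha]}).
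\]
Define $DT_\beta(W)$ in the same way. The series $DT_{exc}(W):=DT_0(W)$ counts contracted subschemes. If $\beta$ is multi-regular and $L\cdot\beta=0$, the rank of $L^{[\alpha]}$ equals the virtual dimension, and these are the usual Euler class integrals.

A point of the Hilbert scheme is a sheaf with a section that survives in every nonzero quotient. The new ingredient is the dual notion.

\begin{definition}
The \emph{dual Hilbert scheme} $\Hilb^\vee_\alpha(W)$ parametrizes pairs $(G,\varphi)$. Here $G$ is a vertical sheaf with $[G[1]]=\alpha$, and $\varphi:H^2(G\otimes L)\to\bC$ is a functional whose pullback to $H^2(G'\otimes L)$ is nonzero for every nonzero subsheaf $G'\subset G$.
\end{definition}

Such a $G$ is zero or pure of dimension two. If $R$ is its schematic support, Serre duality turns $\varphi$ into an injection $G\otimes L\to\omega_R$. The cokernel has dimension at most one, because the dualizing module of an Artin ring has no proper faithful submodule. So a point of $\Hilb^\vee(W)$ is a pure vertical surface $R$, possibly empty, together with a subsheaf of $\omega_R$ that agrees with $\omega_R$ generically.

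The class $\varphi\in\Ext^2(G,L^{-1})$ defines a triangle $L^{-1}[1]\to J\to G$. We will see that the complexes $J$ form a proper algebraic space, open in the moduli space of simple complexes. It therefore has a virtual class. With $I$ denoting the universal ideal sheaf, the \emph{surface term} is
\[
DS_\beta(W)=\sum_{\substack{\alpha+\alpha'\in\beta\\ \alpha'\neq0}}q^{\alpha,\alpha'}\int_{[\Hilb_\alpha(W)]^\vir\times[\Hilb^\vee_{\alpha'}(W)]^\vir}c\big(\RHom(J,I)\big).
\]
The excluded terms with $\alpha'=0$ have $J=L^{-1}[1]$, and they add up to $DT_\beta(W)$. When $\beta$ is multi-regular, $DT_\beta(W)$ counts only curves and points, while each term of $DS_\beta(W)$ involves two homologous surfaces.

By a \emph{rational function} we mean a finite linear combination of the $q^\alpha$, $\alpha\in\beta$, divided by factors $1\pm q^\rho$, where $\rho$ is the class of a nonzero zero-dimensional sheaf. Such a $\rho$ has $\ell(\rho)>0$ and $\theta_\gamma(\rho)\neq0$. A rational function therefore has two expansions, each of which determines it.
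\begin{itemize}
\item The \emph{orbifold expansion} has, for each $C$, finitely many terms with $\ell\leq C$.
\item The \emph{resolution expansion} has, for each $C$, finitely many terms with $\theta_\gamma\geq-C$.
\end{itemize}

\begin{theorem}\label{thm:main}
For every multi-regular $\beta$, the series
\[
\frac{DT_\beta(\cZ)}{DT_0(\cZ)}\qquad\text{and}\qquad\frac{DT_\beta(W)+DS_\beta(W)}{DT_{exc}(W)}
\]
are well defined. They are the orbifold expansion and the resolution expansion of the same rational function.
\end{theorem}

\subsection{Vertex operators}

Let $\bV=\bigoplus_a\bV_a$ be the even rational homology of the even components of $\fM$. Scaling of complexes induces a translation operator $T$ of degree two. For $u\in\bV_{a_1}$ and $v\in\bV_{a_2}$, put
\[
Y(u,z)v=\epsilon(a_1,a_2)\,\Sigma_*\,(e^{zT}\otimes1)\Big((u\times v)\cap\sum_i z^{\chi(a_1,a_2)-i}c_i\big(\RHom(\cE_2,\cE_1)\big)\Big),
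\]
where $\Sigma$ is direct sum and the $\cE_i$ are the universal complexes. By a theorem of Joyce \cite{joyce,gjt}, this makes $\bV$ a vertex algebra. We use the following standard consequences for the residues $u_{(0)}=\operatorname{Res}_zY(u,z)$.
\begin{itemize}
\item The operator $u_{(0)}$ commutes with $T$ and is a derivation of the product $Y$.
\item It vanishes when $u\in T\bV$.
\item We have $u_{(0)}v+v_{(0)}u\in T\bV$.
\end{itemize}

A \emph{descendent} $\tau\in H^*(\fM,\bQ)$ is a polynomial in the K\"unneth components of the Chern character of the universal complex. For $w\in\bV_a$ we write
\[
\langle\tau|w\rangle=\Big(\int_w\tau\Big)\,\bq^a(\bq^e\bq^{e'})^{-1}.
\]
This also makes sense if $w$ is an infinite sum of classes of distinct homological degrees.

\subsection{Virtual classes of auxiliary spaces}\label{sec:virtual}

We will meet spaces $M$ that parametrize a complex together with some linear data. Each is a separated algebraic space with a $\Gm$-action, possibly trivial. Each is the quotient of a quasi-projective scheme by a free action of a reductive group, with both actions linearized. Each has a smooth $\Gm$-invariant map $f:M\to\fM_a$, whose image consists of complexes without negative self-extensions. The following construction is taken from \cite[\S2]{bklt}.

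\begin{proposition}\label{prop:virtual}
These spaces carry equivariant cycles $[M]^\vir$ of dimension $\dim f-\chi(a,a)/2$, with the following properties.
\begin{enumerate}
\item They commute with smooth pullback. On fine moduli spaces of simple complexes they are the Oh--Thomas classes.
\item They satisfy $\Gm$-localization. A fixed component $M_0$ on which the universal complex has only one weight contributes $[M_0]^\vir/e(T_f^{\mathrm{mov}})$.
\item Suppose that a fixed component is a product $M_1\times M_0$ of such spaces, and that the universal complex restricts to $\cE_1e^{\pm z}\oplus\cE_0$. Then it contributes
\[
\epsilon(a_1,a_0)\,\big([M_1]^\vir\times[M_0]^\vir\big)\cap\frac{e\big(\RHom(\cE_0,\cE_1)e^{\pm z}\big)}{e(T_f^{\mathrm{mov}})}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By the equivariant Jouanolou trick \cite{hoyois}, there is an equivariant affine bundle $M'\to M$ with $M'$ an affine scheme. On $M'$, represent $\RHom(\cE,\cE)[1]$ by a self-dual equivariant complex of vector bundles
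\[
B_{-1}\to B_0\to E\to B_0^*\to B_{-1}^*,
\]
with $E$ orthogonal and oriented. The canonical surjection from $\Omega_{M'/\fM}$ to the last cohomology sheaf lifts to $B_{-1}^*$. This makes $B_{-1}$ a subbundle of $B_0\oplus T_{M'/\fM}$. Let $B$ be the quotient. Then $B\to E\to B^*$ is a self-dual obstruction theory for $M'$. Its cone in $E$ is isotropic by the Darboux theorem \cite{bbbj}. Let $[M]^\vir$ be the class that pulls back to the resulting Oh--Thomas class of $M'$.

Passing to an affine scheme smooth over $M'$ pulls back both $E$ and the cone. This proves independence of $M'$ and compatibility with smooth pullback. On a fine moduli space the construction just removes $\Ext^0$ and $\Ext^4$, which gives (1).

Now apply the localization formula \cite[Theorem 7.1]{ot} on $M'$. The fixed part of the obstruction theory is given by the same construction on the fixed locus. In case (3), its cone is the product of the two cones. The moving part is hyperbolic on $T^{\mathrm{mov}}_{M'/\fM}$ in case (2), and on
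\[
T^{\mathrm{mov}}_{M'/\fM}-\RHom(\cE_0,\cE_1)e^{\pm z}
\]
in case (3). The factor coming from $T_{M'/M}^{\mathrm{mov}}$ cancels on descending to $M$. Finally, suppose that $a_0$ and $a_1$ are both odd. Then $(-1,1)$ preserves the product cone and reverses the orientation, so the contribution vanishes, as our convention requires.
\end{proof}

\section{Crepant resolution for stable pairs}\label{sec:pairs}

A \emph{pair} is a sheaf $F\in\cA$ with a linear map $\sigma:\bC\to H^0(F)$. A \emph{copair} is a sheaf $F\in\cA$ with a linear map $\varphi:H^1(F\otimes L)\to\bC$. We call both \emph{framed sheaves}, of class $[F]$. They define complexes $I$ and $J$ by the triangles
\[
F[-1]\to I\to\cO,\qquad L^{-1}[1]\to J\to F[-1].
\]
In each triangle, $\Ext^i$ from the first term to the third vanishes for $i\leq1$. So the triangle is determined by its middle term and deforms uniquely with it. As $H^1(\cO)=0$, framed sheaves with the line $\bC$ left untrivialized form open substacks of $\fM$.

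If $\bC$ is replaced by arbitrary finite-dimensional vector spaces, pairs form an abelian category, and so do copairs. We call an object \emph{unframed} if its vector space is zero. Explicitly:
\begin{itemize}
\item For a pair, every subsheaf of $F$ is an unframed subobject. The unframed quotients are the quotients of $F$ in which $\sigma$ vanishes.
\item For a copair, every quotient of $F$ is an unframed quotient. The unframed subobjects are the subsheaves on which $\varphi$ vanishes.
\end{itemize}

\begin{definition}
Let $\psi$ be a homomorphism from $N$ to an ordered abelian group. A framed sheaf is \emph{$\psi$-semistable} if $\psi\leq0$ on its unframed subobjects and $\psi\geq0$ on its unframed quotients. It is
\begin{itemize}
\item \emph{$(t,\delta)$-semistable} if it is $(\ell_t-\delta d)$-semistable, where $\delta$ is a real number;
\item \emph{PT-stable} if it is $(-d)$-semistable and $F$ is pure;
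\item \emph{$\pi$-stable} if it is $(\theta_\gamma\circ s)$-semistable and $F$ is pure.
\end{itemize}
Here pure means that $F$ has no nonzero zero-dimensional subsheaf.
\end{definition}

The PT-stable pairs are the Pandharipande--Thomas pairs on $\cZ$. The only PT-stable copair has $F=0$. The $\pi$-stable pairs are the analogs on $W$ of Bryan--Steinberg pairs.

For a stability condition $*$ with proper moduli spaces, let $P_*$ and $P'_*$ be the sums, over all classes, of the images in $\bV$ of the virtual classes of pairs and of copairs. Put
\[
\Omega_*=e^{-T}\,Y(P_*,1)P'_* .
\]
Different powers of $z$ lie in different homological degrees, so we may set $z=1$. Unwinding the definitions,
\[
\langle\tau|\Omega_*\rangle=\sum_{\alpha,\alpha'}q^{\alpha,\alpha'}\int\tau(I\oplus Je^{-z})\big|_{z=1}\,c\big(\RHom(J,I)\big),
\]
where the integral is over the product of the two virtual classes. A subscript $\beta$ restricts the sum to $\alpha+\alpha'\in\beta$. In particular, $\langle\tau|\Omega_{PT}\rangle_\beta$ is a descendent stable pair series of $\cZ$ with the insertion $c(R\Gamma(F\otimes L))$.

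\begin{theorem}\label{thm:pairs}
The moduli spaces of PT-stable and of $\pi$-stable framed sheaves are proper. For every curve class $\beta$ and every descendent $\tau$, the series $\langle\tau|\Omega_{PT}\rangle_\beta$ and $\langle\tau|\Omega_\pi\rangle_\beta$ are the orbifold expansion and the resolution expansion of the same rational function.
\end{theorem}

The proof takes up the remainder of this section.

\subsection{Boundedness}

By \eqref{eqn:lt}, $\nu_t=\ell_t/d$ is the slope attached to the generating bundle $\cV_t$. Nironi \cite{nironi} proved that the semistable sheaves with given $\ell_t$ and $d$ form a stack of finite type with a projective good moduli space. This includes the stack of all zero-dimensional sheaves with given $\ell$. We note three consequences for sheaves of degree at most $d_0$.
\begin{itemize}
\item Pure sheaves whose Harder--Narasimhan slopes lie in a bounded interval form a bounded family.
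\item There is a constant $b_t\geq1$ such that a $\nu_t$-semistable sheaf $E$ has $H^1(E\otimes L)=0$ if $\nu_t(E)>b_t$, and $H^0(E)=0$ if $\nu_t(E)<-b_t$.
\item The classes $s(E)$ form a finite set. Since $\gamma$ is irrational, there is an $\varepsilon>0$ with $|\theta_\gamma(s(E))|\geq\varepsilon$ whenever $d(E)>0$.
\end{itemize}

Let $F_{\geq x}$ be the Harder--Narasimhan filtration of a pure framed sheaf with respect to $\nu_t$. By the second point,
\begin{equation}\label{eqn:hn}
\begin{aligned}
&F_{\geq x}\text{ is an unframed subobject for }x>b_t,\\
&F/F_{\geq x}\text{ is an unframed quotient for }x<-b_t.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:delta}
Fix $t$.
\begin{enumerate}
\item For each $\delta$, the $(t,\delta)$-semistable framed sheaves form an open substack of finite type.
\item They have $F=0$ in the case of pairs with $\delta\ll0$, and in the case of copairs with $\delta\gg0$.
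\item In a fixed class and for $\delta\gg0$, they are the PT-stable framed sheaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Semistability forces $F$ to be pure. By \eqref{eqn:hn}, its Harder--Narasimhan slopes lie between $\min(\delta,-b_t)$ and $\max(\delta,b_t)$. In any bounded family, the destabilizing subsheaves and quotients have finitely many Hilbert polynomials. So openness follows from the properness of Quot schemes.

In (2), the framing vanishes. Then $F$ is both an unframed subobject and an unframed quotient, so $F=0$ unless $\delta$ is a possible slope. In (2) and below, extreme values of $\delta$ are always chosen to avoid this discrete set.

For (3), consider the pairs that are PT-stable, or are $(t,\delta)$-semistable for some $\delta>0$. Their slopes are at least $-b_t$, so those of a fixed class are bounded, and so are their cokernels. For $\delta\gg0$, the condition on subsheaves reduces to purity. The condition on quotients says that the cokernel is zero-dimensional.
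\end{proof}

The next estimate is uniform in $t$, which is what the proof of Theorem \ref{thm:pairs} requires. Let $\|F\|$ be the largest absolute value of a Harder--Narasimhan slope of $F$ with respect to $\nu_0$, and put $\|0\|=0$.

\begin{lemma}\label{lem:estimate}
There is a constant $C$, independent of $t\geq1$, such that
\[
\theta_\gamma(F)\leq C-\varepsilon\|F\|
\]
in each of the following cases:
\begin{enumerate}
\item $F$ underlies a $(t,\gamma t)$-semistable framed sheaf;
\item $F$ underlies a $\pi$-stable framed sheaf;
\item $F$ is $\nu_t$-semistable and $\gamma t<\nu_t(F)<\gamma t+1$.
\end{enumerate}
In the last case we also have $\|F\|\geq\varepsilon t/d_0-1$.
\end{lemma}

\begin{proof}
A $\nu_0$-semistable sheaf $E$ is the twist of a member of a fixed bounded family by $H^{\lfloor\nu_0(E)\rfloor}$. Hence $\theta_\gamma(E)=\nu_0(E)\theta_\gamma(s(E))+O(1)$. Summing over the $\nu_0$-Harder--Narasimhan factors of $F$ gives
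\begin{equation}\label{eqn:integral}
\theta_\gamma(F)=\int_0^\infty\theta_\gamma\big(s(F_{\geq x})\big)\,dx-\int_{-\infty}^0\theta_\gamma\big(s(F/F_{\geq x})\big)\,dx+O(1).
\end{equation}
By \eqref{eqn:lt}, we have $\ell_t-\gamma td=\ell+t\,\theta_\gamma\circ s$.

Suppose that $x>b_0$ and $F_{\geq x}\neq0$. Then $\ell(F_{\geq x})>d(F_{\geq x})$. In each of the three cases, semistability and \eqref{eqn:hn} force $\theta_\gamma(s(F_{\geq x}))\leq-\varepsilon$. Similarly, if $x<-b_0$ and $F/F_{\geq x}\neq0$, then $\ell(F/F_{\geq x})<0$, and so $\theta_\gamma(s(F/F_{\geq x}))\geq\varepsilon$. Inserting these bounds in \eqref{eqn:integral} proves the inequality.

In case (3) we have $0<\ell(F)+t\theta_\gamma(s(F))<d(F)$. Therefore $|\ell(F)|\geq\varepsilon t-d(F)$, which gives the last claim.
\end{proof}

The geometry of $W$ enters through the following two lemmas.

\begin{lemma}\label{lem:signs}
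Let $E\in\cA$ be nonzero.
\begin{enumerate}
\item If $d(E)>0$, then $\theta_\gamma(s(E))>0$ for $E\in\cT$, and $\theta_\gamma(s(E))<0$ for $E\in\cF$.
\item If $d(E)=0$, then $\theta(E)>0$ for $E\in\cT$, and $\theta(E)\leq0$ for $E\in\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Riemann--Roch, $\theta(s(E))=-A\cdot H\cdot\ch_2(E)$. If $d(E)=0$, then $\theta(E)=-A\cdot\ch_3(E)$. This settles the case $E\in\cF$.

If $E=G[1]\in\cT$, then $\pi_*G=0$. So $G$ has dimension two if $d(E)>0$, and dimension one if $d(E)=0$. No surface is contracted to a point, so in the first case $\theta(s(E))\geq1>\gamma d(E)$.
\end{proof}

\begin{lemma}\label{lem:limit}
Semistability for $\theta_\gamma\circ s$ is an open condition. In a bounded family of framed sheaves, $(t,\gamma t)$-semistability is equivalent to $\pi$-stability for $t\gg0$.
\end{lemma}

\begin{proof}
A framed sheaf has a largest unframed subobject $E$ and a largest unframed quotient $Q$. For a pair, $E=F$ and $Q=\coker(\cO\to F)$. For a copair, $Q=F$. To find $E$ in this case, put $\bD=\mathcal Ext^3(-,\cO_\cZ)$ and view $\varphi$ as a map $L\to\bD F$. Then $E$ is the preimage in $F$ of $\bD(\coker\varphi)\subset\bD\bD F$. So $E$ and $Q$ are bounded when the framed sheaf is.

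By Lemma \ref{lem:signs}, $(\theta_\gamma\circ s)$-semistability fails exactly when the $\cT$-part of $E$ or the $\cF$-part of $Q$ has positive degree, and that part is then destabilizing. These parts are cohomology sheaves of $\Phi^{-1}E$ and $\Phi^{-1}Q$, so they too are bounded. Openness again follows from the properness of Quot schemes.

It also follows that a member of the family that is not $\pi$-stable is unstable for $\ell+t\,\theta_\gamma\circ s$, for all $t$ beyond a uniform bound. For the converse, note that in a bounded family $\ell$ is bounded above on subsheaves and bounded below on quotients.
\end{proof}

\subsection{Crossing a wall}\label{sec:wall}

Given $\psi$, call $E\in\cA$ a \emph{wall sheaf} if $\psi(E)=0$ and $\psi\leq0$ on its subsheaves. Fix one of the two kinds of framing. Let $\fS(\alpha)$ be the stack of $\psi$-semistable framed sheaves of class $\alpha$. It contains two loci:
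\begin{itemize}
\item $M_+(\alpha)$, where there is no nonzero unframed quotient with $\psi=0$;
\item $M_-(\alpha)$, where there is no nonzero unframed subobject with $\psi=0$.
\end{itemize}

Let $\cC$ be a set of classes that is closed under subtracting classes of wall sheaves. We say that $\psi$ is \emph{admissible} on $\cC$ if the following hold.
\begin{itemize}
\item For $\alpha\in\cC$, the stack $\fS(\alpha)$ is open in the stack of framed sheaves and is of finite type.
\item The wall sheaves of each class form an open substack with a proper good moduli space.
\item Either $\psi=\ell_t-\delta d$, in which case we put $|\alpha|=d(\alpha)$; or all wall sheaves are zero-dimensional, in which case we put $|\alpha|=\ell(\alpha)$ and $t=0$.
\end{itemize}

\begin{proposition}\label{prop:wall}
Let $\psi$ be admissible on $\cC$. Suppose that all the $M_+(\alpha)$, or all the $M_-(\alpha)$, are proper for $\alpha\in\cC$. Then both are. In classes of $\cC$, their virtual classes satisfy $P_-=\Gamma P_+$, where
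\begin{equation}\label{eqn:gamma}
\Gamma=\sum_{r\geq0}\ \sum_{\alpha_1,\dots,\alpha_r}\ \prod_{i=1}^r\frac{1}{|\alpha_i|+\dots+|\alpha_r|}\ (j_{\alpha_r})_{(0)}\cdots(j_{\alpha_1})_{(0)}.
\end{equation}
Here the $\alpha_i$ run over the classes of nonzero wall sheaves. The element $j_\alpha\in\bV_{-\alpha}/T\bV_{-\alpha}$ is represented by an algebraic cycle of dimension $1-\chi(\alpha,\alpha)/2$ in a proper family of wall sheaves. It is the same for pairs and copairs. When $\psi=\ell_t-\delta d$, tensoring by $H$ carries $j_\alpha$ to the element $j_{\alpha\otimes H}$ of the wall $\delta+1$, up to the sign that compares the two orientations.
\end{proposition}

The coefficient in \eqref{eqn:gamma} is the integral of $\prod x_i^{|\alpha_i|-1}$ over $1>x_1>\dots>x_r>0$. So $\Gamma$ is the path-ordered exponential of the derivations $\sum_\alpha x^{|\alpha|-1}(j_\alpha)_{(0)}$, and it preserves the product $Y$. Applying the proposition to both pairs and copairs gives
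\begin{equation}\label{eqn:omega}
\Omega_-=\Gamma\,\Omega_+ .
\end{equation}
The inverse $\Gamma^{-1}$ has the same shape as \eqref{eqn:gamma}, with other coefficients that depend only on the numbers $|\alpha_i|$.

\begin{proof}
\emph{Step 1: good moduli spaces.} The stack of framed sheaves with an untrivialized line is affine over $\Coh(\cZ)\times B\Gm$. It is therefore $\Theta$-reductive and S-complete \cite[\S\S3, 7]{ahlh}. Give the line the weight $-\psi(\alpha)$, so that semistability means $\psi\leq0$ on all subobjects.

We check that both properties pass to the semistable locus. In the test for $\Theta$-reductivity, the added point is the graded object of a semistable object, for a filtration whose steps have $\psi=0$. In the test for S-completeness, it is the common graded object of two semistable objects with opposite filtrations. Corresponding steps have complementary classes and $\psi\leq0$, so again they have $\psi=0$. In both cases the added point is semistable. A finite type stack over $\bC$ with affine diagonal and these two properties has a separated good moduli space \cite[Theorem A]{ahlh}. Call this space $S$.

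Choose the sign for which the spaces $M_\pm$ are known to be proper. Every point of $\fS(\alpha)$ degenerates to the direct sum of a point of some $M_\pm(\alpha_0)$ and a wall sheaf. Only finitely many $\alpha_0$ occur, as $\fS(\alpha)$ is bounded. So $S$ is covered by the images of finitely many proper spaces, and $S$ is proper.

Over a proper good moduli space we can apply geometric invariant theory to any projective bundle or flag bundle. The semistable locus of a relatively ample line bundle has a good moduli space that is projective over the base. If its stabilizers are trivial, it is a proper algebraic space.

\emph{Step 2: the classes $j_\alpha$.} Put $U(F)=H^0(\cV_t^\vee\otimes F\otimes H^n)$. For $n\gg0$, this functor is exact on the bounded families that occur, and it defines a vector bundle of rank $u(\alpha)$. On wall sheaves, $u(\alpha)$ is a positive constant times $|\alpha|$.

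Let $M_U(\alpha)$ parametrize a wall sheaf $E$ together with a vector $\sigma\in U(E)$ that does not lie in $U(E')$ for any proper wall subsheaf $E'$. This is a stable locus in $\bP(U)$, taken modulo scalars, with no strictly semistable points. So it is proper. It maps smoothly to $\fM_{-\alpha}$ by $E\mapsto E[-1]$. Let $J_U(\alpha)\in\bV_{-\alpha}$ be the image of $[M_U(\alpha)]^\vir\cap e(U/\cO\sigma)$, and put
\[
j_\alpha=\pm\frac{|\alpha|}{u(\alpha)}J_U(\alpha).
\]
The sign is universal and is fixed in Step 3.

We claim that $j_\alpha$ is independent of $n$ modulo $T\bV$. Let $U'$ be a second choice, of rank $u'$. Let $\Gm$ act on $M_{U\oplus U'}(\alpha)$ by scaling the second vector. The fixed loci are $M_U(\alpha)$, $M_{U'}(\alpha)$, and the products $M_{U'}(\alpha_2)\times M_U(\alpha_1)$ with $\alpha_1+\alpha_2=\alpha$. Insert the class $c_{u+u'-2}((U\oplus U')/\cO)$, localize, and take the coefficient of $z^{-1}$. On the products, the insertion cancels $e(T_f^{\mathrm{mov}})$ and leaves the Euler classes of the two factors. Proposition \ref{prop:virtual} gives
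\[
u'(\alpha)J_U(\alpha)-u(\alpha)J_{U'}(\alpha)\equiv\pm\sum_{\alpha_1+\alpha_2=\alpha}J_{U'}(\alpha_2)_{(0)}J_U(\alpha_1)\pmod{T\bV}.
\]
By induction on $|\alpha|$, the right side is a constant times $\sum J_U(\alpha_2)_{(0)}J_U(\alpha_1)$. This lies in $T\bV$ by skew-symmetry, which proves the claim. Tensoring by $H$ only shifts $n$, so the last assertion of the proposition follows.

\emph{Step 3: flags.} Put $u=u(\alpha)$, and consider the bundle of full flags $U_1\subset\dots\subset U_u=U$ over $\fS(\alpha)$. A subobject with $\psi=0$ determines the set of indices in $\{1,\dots,u\}$ at which its induced flag jumps. The corresponding quotient is assigned the complementary set.

Rational weights $\xi_1>\dots>\xi_u$ on the lines $U_i/U_{i-1}$ give a relatively ample line bundle. By the Hilbert--Mumford criterion, a flagged object is semistable exactly when the sum of the $\xi_i$ over the index set is nonpositive for unframed subobjects with $\psi=0$, and nonnegative for unframed quotients with $\psi=0$.

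For $0\leq k\leq u$, let $M^k(\alpha)$ be the locus where these subobjects have smallest index greater than $k$, and these quotients have smallest index at most $k$. It is the stable locus when $\xi_1,\dots,\xi_k$ are large and the remaining weights are negative. So it is proper. Moreover, $M^0(\alpha)$ and $M^u(\alpha)$ are the full flag bundles over $M_+(\alpha)$ and $M_-(\alpha)$, which are therefore both proper.

Let $A^k(\alpha)\in\bV$ be the image of $[M^k(\alpha)]^\vir$ capped with the Euler class of the tangent bundle along the flags. Then
\[
A^0(\alpha)=u!\,P_+(\alpha),\qquad A^u(\alpha)=u!\,P_-(\alpha).
\]

To pass from $M^{k-1}$ to $M^k$, choose negative weights $\xi_{k+1},\dots,\xi_u$ with distinct subset sums. Let $\xi_k$ increase from a small negative value to a large one, and keep the earlier weights larger still. Each set $\Lambda\subset\{1,\dots,u\}$ with smallest element $k$ has total weight zero at exactly one moment, and these moments are distinct. No other nonempty set ever has weight zero. At the moment belonging to $\Lambda$, a polystable object that is not stable has two summands:
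\begin{itemize}
\item a point of $M^{k-1}(\alpha-\alpha_1)$;
\item a flagged wall sheaf of class $\alpha_1$ with index set $\Lambda$, whose first line defines a point of $M_U(\alpha_1)$.
\end{itemize}
Its stabilizer is $\Gm$, acting with weight one on $\cL=U_k/U_{k-1}$. The other semistable objects have trivial stabilizer.

The master space \cite{thaddeus} of this variation is an open part of $\bP(\cL\oplus\cO)$. It has trivial stabilizers and is proper. The fixed loci of the fiberwise $\Gm$-action are $M^{k-1}(\alpha)$, $M^k(\alpha)$, and the loci of direct sums just described. Insert the Euler class of the tangent bundle along the flags, localize, and take the coefficient of $z^{-1}$. On the direct sums, the moving part of this Euler class cancels $e(T_f^{\mathrm{mov}})$. Integrating out the flags on the wall sheaf gives a factor $(u(\alpha_1)-1)!$. We obtain
\[
A^k(\alpha)-A^{k-1}(\alpha)=\pm\sum_{\alpha_1}\ \sum_{\substack{|\Lambda|=u(\alpha_1)\\ \min\Lambda=k}}(u(\alpha_1)-1)!\ J_U(\alpha_1)_{(0)}A^{k-1}(\alpha-\alpha_1).
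\]
The sign is universal, and it is the one used in the definition of $j_\alpha$.

Iterate this recursion, starting from $k=u$. Write $\alpha=\alpha_0+\dots+\alpha_r$ and $u_i=u(\alpha_i)$. The number of disjoint sets $\Lambda_1,\dots,\Lambda_r$ of sizes $u_1,\dots,u_r$ with increasing minima is
\[
\frac{u!}{u_0!\,u_1!\cdots u_r!}\prod_{i=1}^r\frac{u_i}{u_i+\dots+u_r}.
\]
The factorials cancel. Since $u_i$ is proportional to $|\alpha_i|$ for $i\geq1$, what remains is \eqref{eqn:gamma}.
\end{proof}

\subsection{Re-expansion}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Fix $t$. The possible values of $\nu_t$ form a discrete set of rational numbers, and $(t,\delta)$-semistability is constant between them. At such a value $\delta$, the function $\ell_t-\delta d$ is admissible by Lemma \ref{lem:delta} and Nironi's theorem. The spaces $M_+$ and $M_-$ are the moduli spaces just above and just below $\delta$.

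Start from the chambers of Lemma \ref{lem:delta}(2), where the moduli spaces are points or empty. Proposition \ref{prop:wall} then shows that the moduli spaces in all chambers are proper. This includes the PT-stable ones. Next, Lemma \ref{lem:estimate} shows that the framed sheaves of a fixed class that are $\pi$-stable, or $(t,\gamma t)$-semistable for some $t\geq1$, form a single bounded family. So Lemma \ref{lem:limit} shows that the $\pi$-stable spaces are proper too.

The same estimate shows that a fixed class is a sum of the classes of such a pair and such a copair in only finitely many ways. Thus $\Omega_\pi$ is well defined, and
\begin{equation}\label{eqn:converge}
\Omega_{t,\gamma t}=\Omega_\pi\qquad\text{in each fixed class, for }t\gg0 .
\end{equation}

Now fix $t\geq1$ and cross all the walls $\delta>\gamma t$, using \eqref{eqn:omega}. This gives
\begin{equation}\label{eqn:master}
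\langle\tau|\Omega_{PT}\rangle=\langle\tau|\Omega_{t,\gamma t}\rangle+\sum_{r\geq1}\sum\kappa\,\big\langle\tau\big|(j_{\alpha_r})_{(0)}\cdots(j_{\alpha_1})_{(0)}\Omega_{t,\gamma t}\big\rangle .
\end{equation}
The inner sum is over classes of $\nu_t$-semistable sheaves with
\[
\gamma t<\nu_t(\alpha_1)\leq\dots\leq\nu_t(\alpha_r).
\]
The rational number $\kappa$ depends only on the degrees $d(\alpha_i)$ and on which of these inequalities are strict. In degree at most $d_0$, we have $r\leq d_0$, and $\Omega_{t,\gamma t}$ has components $w\in\bV_{e+e'-\alpha_0}$ for only finitely many $\alpha_0$.

Write $\alpha_i=\bar\alpha_i\otimes H^{k_i}$ with $\gamma t<\nu_t(\bar\alpha_i)<\gamma t+1$. There are finitely many choices for $w$, for the $\bar\alpha_i$, and for the pattern of strict inequalities. Fix one such choice.

We claim that the corresponding term of \eqref{eqn:master} is a quasi-polynomial in $k_1,\dots,k_r$, multiplied by
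\[
q^{\alpha_0+\sum\bar\alpha_i}\prod_i\big(q^{s(\bar\alpha_i)}\big)^{k_i}.
\]
Apart from signs, its coefficient is the iterated residue, in $z_1,\dots,z_r$, of
\[
\int_{j_{\bar\alpha_r}\times\dots\times j_{\bar\alpha_1}\times w}\tau\Big(\bigoplus_{i=0}^r\cE_iH^{k_i}e^{z_i}\Big)\prod_{0\leq m<i\leq r}e\Big(\RHom(\cE_mH^{k_m},\cE_iH^{k_i})\,e^{z_i-z_m}\Big),
\]
where $z_0=k_0=0$. The ranks of the complexes $\RHom$ do not depend on the $k_i$. Indeed, $N_0$ is orthogonal to $N$ by \eqref{eqn:orthogonal}. It is also orthogonal to $e+e'$, because $L$ is pulled back from $Z$. It is not orthogonal to $e$ alone, and this is why copairs are needed.

By Grothendieck--Riemann--Roch, the Chern classes in the integrand are polynomials in the $k_i$. Only finitely many homological degrees of $w$ contribute, and these do not depend on the $k_i$. So the residue is a polynomial.

As for the signs, tensoring by $H$ transports orientations and commutes with direct sums. It therefore acts as a ring automorphism on the symbols $\bq^a$. It sends $\bq^{-\bar\alpha_i}$ to $x_i\bq^{-\bar\alpha_i}$, where $x_i=\pm q^{s(\bar\alpha_i)}$, and it sends $x_i$ to $\pm x_i$. Hence the sign of the term depends only on the $k_i$ modulo $4$. This proves the claim.

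Change variables to $n_i=k_i-k_{i-1}$. Each $n_i$ is subject to exactly one of the conditions $n_i=0$, $n_i\geq0$, or $n_i\geq1$. The class of the term is
\[
\alpha_0+\sum_i\bar\alpha_i+\sum_in_i\rho_i,\qquad\text{where }\rho_i=s(\bar\alpha_i+\dots+\bar\alpha_r).
\]
Each $\rho_i$ is the class of a nonzero zero-dimensional sheaf. So the sum over the $n_i$ is the orbifold expansion of a rational function. Consequently $\langle\tau|\Omega_{PT}\rangle_\beta$ is the orbifold expansion of a rational function $f$, and $f$ does not depend on $t$.

We now compute the resolution expansion of $f$. For a quasi-polynomial $p$, the series
\[
\sum_{n\geq m}p(n)x^n\qquad\text{and}\qquad-\sum_{n<m}p(n)x^n
\]
are expansions of the same rational function. We apply this, with $m=0$ or $m=1$, to each free variable $n_i$ for which $\theta_\gamma(\rho_i)>0$. After that, every term has $n_i\theta_\gamma(\rho_i)\leq0$ for all $i$. By Lemma \ref{lem:estimate}, every term with $r\geq1$ then lies in a class on which $\theta_\gamma$ is at most
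\[
\theta_\gamma(\alpha_0)+\sum_i\theta_\gamma(\bar\alpha_i)\leq C'-\varepsilon^2t/d_0 ,
\]
where $C'$ does not depend on $t$.

So in any fixed class, the resolution expansion of $f$ agrees with $\langle\tau|\Omega_{t,\gamma t}\rangle_\beta$ for $t\gg0$. By \eqref{eqn:converge}, it equals $\langle\tau|\Omega_\pi\rangle_\beta$.
\end{proof}

\section{Compatibility with zero-dimensional sheaves}\label{sec:points}

It remains to pass from stable pairs to Hilbert schemes, on both $\cZ$ and $W$. Only zero-dimensional wall sheaves are involved, and they act by scalars.

\begin{lemma}\label{lem:scalar}
Let $\Gamma$ be the operator of a wall whose wall sheaves are zero-dimensional. There is a series $f_\Gamma$, supported on their classes and with constant term $1$, such that
\[
\langle1|\Gamma w\rangle=f_\Gamma\,\langle1|w\rangle
\]
for all multi-regular $\alpha$ and all $w\in\bV_{e+e'-\alpha}$.
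\end{lemma}

\begin{proof}
For $\rho\in N_0$, the cycle $j_\rho$ has dimension one, and $\chi(\rho,e+e'-\alpha)=0$. By the definition of $Y$,
\[
\langle1|(j_\rho)_{(0)}w\rangle=\Big(\int_{j_\rho}c_1\big(\RHom(e+e'-\alpha,\cE)\big)\Big)\,\bq^{-\rho}\,\langle1|w\rangle .
\]
Represent $j_\rho$ by smooth projective curves. On the product of $W$ with such a curve, $\cE$ is supported in codimension at least three. Since $\ch(\alpha)$ also begins in codimension three, Grothendieck--Riemann--Roch shows that the integral does not depend on $\alpha$. Now apply \eqref{eqn:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the orbifold. Take $\psi=-d$, so that the wall sheaves are all the zero-dimensional sheaves. A pair is semistable when its cokernel is zero-dimensional, and a copair is semistable when $F$ is zero-dimensional. These conditions are open.

Let $F_0\subset F$ denote the maximal zero-dimensional subsheaf. For a semistable pair, $F/F_0$ is PT-stable, so its slopes are bounded below by \eqref{eqn:hn}. In a fixed class this bounds both $F/F_0$ and $\ell(F_0)$. Thus $\psi$ is admissible.

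For pairs, $M_-$ is the space of PT-stable pairs and $M_+$ is $\Hilb(\cZ)$. For copairs, both spaces consist of the single point $F=0$. By \eqref{eqn:omega} and Lemma \ref{lem:scalar}, the series $DT_\beta(\cZ)$ is $\langle1|\Omega_{PT}\rangle_\beta$ times a factor that does not depend on the multi-regular class $\beta$. Taking $\beta=0$ identifies the factor, and so
\begin{equation}\label{eqn:orb}
DT_\beta(\cZ)=DT_0(\cZ)\,\langle1|\Omega_{PT}\rangle_\beta .
\end{equation}

For the resolution we use the lexicographically ordered functions
\[
\psi_\mu=(\theta_\gamma\circ s,\ \theta-\mu\ell),\qquad \mu\leq0 .
\]
A framed sheaf is $\psi_\mu$-semistable exactly when
\begin{enumerate}
\item[(a)] it is $(\theta_\gamma\circ s)$-semistable,
\item[(b)] its zero-dimensional subsheaves have $\theta\leq\mu\ell$, and
\item[(c)] its zero-dimensional unframed quotients have $\theta\geq\mu\ell$.
\end{enumerate}
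If (a) and (b) hold, then $F/F_0$ is $\pi$-stable, and Lemma \ref{lem:estimate} gives
\begin{equation}\label{eqn:torsion}
\theta_\gamma(F)\leq C-\varepsilon\|F/F_0\|-\gamma\ell(F_0).
\end{equation}

Fix a constant $C''$, and let $\cC$ be the set of classes of degree at most $d_0$ with $\theta_\gamma\geq-C''$. By \eqref{eqn:torsion}, the framed sheaves with class in $\cC$ that satisfy (a) and (b) are bounded, uniformly in $\mu$. Suppose that one of them has a zero-dimensional unframed quotient $Q$ with $\theta(Q)\leq0$. The kernel also satisfies (a) and (b), so \eqref{eqn:torsion} gives $\gamma\ell(Q)\leq C+C''$.

Thus (b) and (c) only have to be tested on sheaves of bounded length. Together with Lemma \ref{lem:limit}, this shows that $\psi_\mu$-semistability is open. It also shows that, on $\cC$, it changes at only finitely many rational values of $\mu$. The wall sheaves are the zero-dimensional sheaves that are semistable for $\theta-\mu\ell$. Their good moduli spaces are projective over those of all zero-dimensional sheaves. So each of these walls is admissible on $\cC$.

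For $\mu\ll0$, the semistable objects are the $\pi$-stable ones. Crossing the walls in turn, we reach the spaces $M_+$ of the wall $\mu=0$, and these are therefore proper. By Lemma \ref{lem:signs}, they consist of the framed sheaves whose unframed subobjects lie in $\cF$ and whose unframed quotients lie in $\cT$. We identify these spaces.

For a pair, the conditions say that $F$ is a sheaf on $W$, and that no nonzero map from $F$ to an object of $\cF$ kills $\sigma$. Since $\cF$ is closed under quotients in $\Coh(W)$, this means that $\cO_W\to F$ is surjective. Every vertical quotient of $\cO_W$ lies in $\cF$. So $M_+(\alpha)=\Hilb_\alpha(W)$.

For a copair, the conditions say that $F=G[1]\in\cT$, and that $\varphi$ kills no nonzero map from an object of $\cT$ to $F$. Equivalently, $\varphi$ is nonzero on every nonzero subsheaf of $G$. Conversely, let $G\otimes L\subset\omega_R$ be a point of $\Hilb^\vee(W)$, and suppose that $R^1\pi_*C=0$. Then
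\[
\Hom(C,\omega_R)^*=H^2(C|_R)=H^1\big(R^1\pi_*(C|_R)\big)=0 .
\]
Hence $G[1]\in\cT$, and $M_+(\alpha)=\Hilb^\vee_\alpha(W)$.

For this final stability condition, $\langle1|\Omega\rangle_\beta$ is therefore $DT_\beta(W)+DS_\beta(W)$. By \eqref{eqn:torsion}, it has finitely many terms with $\theta_\gamma$ above any given bound. Apply Lemma \ref{lem:scalar} at each wall and let $C''\to\infty$. The product of the factors $f_\Gamma^{-1}$ converges, because wall sheaves have $\theta_\gamma\leq-\gamma\ell$. Taking $\beta=0$ identifies this product, and so
\begin{equation}\label{eqn:res}
DT_\beta(W)+DS_\beta(W)=DT_{exc}(W)\,\langle1|\Omega_\pi\rangle_\beta .
\end{equation}
The theorem follows from \eqref{eqn:orb}, \eqref{eqn:res}, and Theorem \ref{thm:pairs} with $\tau=1$.
\end{proof}

\section{The surface term}\label{sec:surface}

Write $H\cdot\beta=\chi(s(\beta))$. For the class of a curve in $W$, this is the usual degree. Let $h$ be the least $H$-degree of a curve in the singular locus of $Z$.

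\begin{proposition}\label{prop:low}
If $\beta$ is multi-regular and $H\cdot\beta<2h$, then $DS_\beta(W)=0$. In this range \eqref{eqn:bcy} holds as an equality of rational functions.
\end{proposition}

\begin{proof}
Suppose that a subscheme $Y$ and a nonzero sheaf $G\otimes L\subset\omega_R$ contribute to $DS_\beta(W)$. Since $\ch_2(\beta)=0$, the subscheme $Y$ contains a vertical surface. The number $\chi(s(\cO_Y))$ is the degree of the support cycle of $\pi_*\cO_Y$, so it is at least $h$. By Serre duality,
\[
\chi\big(s(G[1])\big)=\chi\big(s(\cO_R)\big)+\chi\big(s(\omega_R/(G\otimes L))\big)\geq h .
\]
Adding the two inequalities gives $H\cdot\beta\geq2h$.
\end{proof}

This bound is sharp. Let $X\subset\bP^5$ be the sextic $f_{5,1}+f_{3,3}+f_{1,5}=0$, where $f_{i,j}$ is a general form of bidegree $(i,j)$ in $(x_0,x_1,x_2)$ and $(y_0,y_1,y_2)$. It is smooth by Bertini's theorem, together with the fact that three general plane quintics have no common zero. The involution $y\mapsto-y$ preserves the holomorphic volume form, and its fixed locus consists of the planes $x=0$ and $y=0$. So $\cZ=[X/\bZ_2]$ is strict Calabi-Yau, with transverse $A_1$-singularities along two planes.

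The resolution $W$ is the hypersurface $u^2f_{5,1}+uvf_{3,3}+v^2f_{1,5}=0$ in the bundle $\bP(\cO(2,0)\oplus\cO(0,2))$ over $\bP^2\times\bP^2$. This hypersurface is ample. Hence $H^3(W,\bZ)=0$ by the Lefschetz theorem, and $\fM$ is orientable.

\begin{proposition}\label{prop:example}
For this orbifold, let $L$ be a sufficiently high power of $H$. Then there is a multi-regular class $\beta$ with $H\cdot\beta=2h$ and $DS_\beta(W)\neq0$. In particular, \eqref{eqn:bcy} fails.
\end{proposition}

\begin{proof}
Let $n$ be the degree of $L$ on a line in either plane. Let $R\subset W$ be the ruled surface over a line in the first plane. Put
\[
\alpha=[\cO_R],\qquad\alpha'=[\omega_R\otimes L^{-1}[1]],
\]
and let $\beta$ be the coset of $\alpha+\alpha'$. Then $\beta$ is multi-regular and $H\cdot\beta=2h$. We compute the coefficient of $q^{\alpha+\alpha'}$ in $DS_\beta(W)$.

Let $\phi$ be the fiber class of $R$. The normal bundle of $R$ is an extension of $\cO(K_R-\phi)$ by $\cO(\phi)$, where $K_R-\phi$ is the restriction of the exceptional divisor. The curve class $\ch_3(\alpha+\alpha')=n\phi-K_R$ has degree $-2n-10$ on that divisor. It has degree zero on the other exceptional divisor.

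Suppose that $(Y,G)$ contributes to the coefficient. Then both inequalities in the proof of Proposition \ref{prop:low} are equalities. So $Y$ contains the ruled surface $R_1$ over a line, with $I_{R_1}/I_Y$ contracted. Likewise $G\otimes L\subset\omega_{R_2}$ for the ruled surface $R_2$ over a line, with contracted quotient. The surfaces $R_1$ and $R_2$ are homologous, so they lie over the same plane. If this were the second plane, the total curve class would have negative degree on the second exceptional divisor. So it is the first plane. The classes of the two contracted sheaves then sum to zero, and both sheaves vanish.

Thus only $\Hilb_\alpha(W)\times\Hilb^\vee_{\alpha'}(W)$ contributes, and each factor is the plane of lines. The normal bundle of $R$ has a two-dimensional space of sections, so this plane is reduced. The virtual dimension is $\chi(\cO_R)-R^2/2=2$. Hence the virtual class of the first factor is its fundamental class, up to sign. The same holds for the second factor, since $J=I_{R_2}^\vee\otimes L^{-1}[1]$.

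Up to sign, the coefficient is therefore
\[
\int_{\bP^2\times\bP^2}c(B_1+B_2-B_{12}),
\]
where
\[
B_i=R\Gamma(\cO_{R_i}\otimes L),\qquad B_{12}=R\Gamma(\cO_{R_1}\otimes^{\mathbf L}\cO_{R_2}\otimes L).
\]
The bundle $B_i$ is the $n$-th symmetric power of the rank two tautological bundle on the $i$-th factor. So $c_1(B_i)=O(n^2)$ and $c_2(B_i)=n^4/8+O(n^3)$. The Chern character of $\cO_{R_1}\otimes^{\mathbf L}\cO_{R_2}$ begins in codimension four, so Grothendieck--Riemann--Roch gives $c_k(-B_{12})=O(n^k)$. The integral is thus $n^8/64+O(n^7)$, which is nonzero for large $n$.
\end{proof}

\end{document}
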